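\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ft}{\mathbb{F}_2}
\newcommand{\vb}[1]{\mathbf{#1}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\DD}{\mathfrak{D}}
\newcommand{\SL}{\mathfrak{S}_L}
\newcommand{\lea}{\le_{\mathrm{E}}}

\title{On a limit variety of groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We exhibit a group of $3\times3$ matrices whose laws have no finite basis, although every proper subvariety of the variety it generates is finitely based. This answers the request for an explicit limit variety of groups in Problem 4.46 of the Kourovka Notebook. As a consequence, we obtain a subgroup of $\GL_4(\Z[i])$ that has a nilpotent subgroup of index $16$ and is not finitely based. Hence neither polycyclic groups nor linear groups need have a finite basis of laws.
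\end{abstract}

\section{Introduction}

A variety of groups is \emph{finitely based} if it can be defined by finitely many laws, and a group is finitely based if the variety it generates is. In the present paper we are concerned with the following question: what does a smallest variety without a finite basis look like?

In 1964 S.~Oates and M.~Powell \cite{OP} proved that finite groups are finitely based. D.~Cohen \cite{Co} did the same for metabelian groups, and after work of R.~Bryant and M.~Newman \cite{BN}, A.~Krasilnikov \cite{Kr} extended this to all groups with nilpotent commutator subgroup. Varieties without a finite basis were found in 1970 by A.~Olshanskii \cite{Ol}, S.~Adian \cite{Ad}, and M.~Vaughan-Lee \cite{VL}. Surveys are given in \cite{GK03,Dr}.

A \emph{limit variety} is one that is not finitely based while all its proper subvarieties are. By Zorn's Lemma, every variety without a finite basis contains a limit variety. Newman \cite{Ne} showed that there are infinitely many limit varieties of groups, and P.~Kozhevnikov \cite{Ko} that there are continuum many. These arguments do not identify any one of them. Olshanskii \cite[Problem 4.46]{KN} asked for an explicit example, given by its laws or by a generating group, and to our knowledge none has been found. The closest result that we know is due to C.~K.~Gupta and Krasilnikov \cite{GK01}. They gave an example among \emph{bigroups}, which are groups with an idempotent endomorphism as an additional operation. We will prove that the group $\Gamma$ defined in Section~\ref{sec:gv} generates a limit variety of groups (Theorem~\ref{thm:limit}).

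Krasilnikov's theorem applies to all connected soluble linear groups. As far as we know, it has remained open whether it can be combined with the Oates--Powell Theorem to cover all linear groups, or at least all polycyclic groups. Corollary~\ref{cor:poly} answers both questions in the negative. The counterexample is an extension of a finitely generated nilpotent group of class $2$ by a group of order $16$.

\section{Groups and Varieties} \label{sec:gv}

Our terminology is that of \cite{HN}. We write $a^b=b^{-1}ab$, $[a,b]=a^{-1}a^b$, and $[a,b,c]=[[a,b],c]$. Let $F$ be the free group on $x_1,x_2,\ldots$, and let $F_n:=\langle x_1,\ldots,x_n\rangle$. By $\omega\mapsto\omega^*$ we denote the linear extension of $g\mapsto g^{-1}$ to a group ring.

For a group $G$, let $\Phi(G)$ be the subgroup generated by all squares, and let $U(G)$ be the subgroup generated by all $g^4$ and $[g^2,h]$. Let $\DD$ be the variety of groups $H$ with $U(H)=1$. For $H\in\DD$, the subgroup $\Phi(H)$ is central and elementary abelian, and $[g,h]=g^2h^2(gh)^2$.

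Let $\Xi:=\Ft[\xi_1,\xi_2,\ldots]/(\xi_1^2,\xi_2^2,\ldots)$. Let $\Lambda$ be the $\Xi$-algebra generated by $t_1,t_2,\ldots$ subject to
\begin{equation} \label{eq:rel}
 t_i^2=1+\xi_i,\qquad t_jt_i=(1+\xi_i\xi_j)\,t_it_j,
\end{equation}
and let $T$ be the group of units of $\Lambda$ generated by the $t_i$. We write $\Xi_n$, $\Lambda_n$, $T_n$ when only the first $n$ generators are used. For a ring $R$ and a subgroup $H$ of $\GL_d(R)$, let $\Gamma(R,H)$ be the group of all block matrices
\[
 (t;r,s,\gamma):=\begin{pmatrix}1&r&\gamma\\0&t&s\\0&0&1\end{pmatrix}
 \qquad(t\in H,\ r\in R^{1\times d},\ s\in R^{d\times1},\ \gamma\in R).
\]
The group that we study, with $d=1$, is
\[ \Gamma:=\Gamma(\Lambda,T). \]

Two tools yield the finite bases for the proper subvarieties of $\var\Gamma$. The first is the following result.

\begin{thm}[Krasilnikov \cite{Kr}] \label{thm:kr}
Every variety of groups with nilpotent commutator subgroups is finitely based.
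\end{thm}

The second is the method by which E.~Aichinger, P.~Mayr, and R.~McKenzie \cite{AMM} proved that finite algebras with few subpowers are finitely related. They encode a closed set of functions by the strings at which two of its members first differ in lexicographic order. They then show that this information is monotone under embeddings of strings, and apply a version of Higman's Theorem. In \cite{AMM} the information passes from long strings to short ones, which gives a descending chain condition. In our setting it passes from short strings to long ones and gives an ascending chain condition (Lemma~\ref{lem:acc}). The use of Higman's Theorem for laws of groups goes back to Cohen \cite{Co}.

To show that $\Gamma$ has no finite basis, we let a long product of squares act on an extraspecial $2$-group. This idea comes from the examples in \cite{VL,Br,Kl,GK95}. The law that we use, \eqref{eq:law}, is akin to the torsion elements that C.~K.~Gupta \cite{Gu} found in free centre-by-metabelian groups.

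\section{Preliminaries from order theory} \label{sec:order}

Let $A$ be a finite linearly ordered set, and let $A^+$ be the set of nonempty strings over $A$. We write $\vb a\lea\vb b$ if $\vb b$ arises from $\vb a$ by inserting letters. By Higman's Theorem \cite{Hi}, every infinite sequence in $A^+$ has terms $\vb a_i\lea\vb a_j$ with $i<j$. Consequently, in every subset of $A^+$, each ascending chain of upward closed sets is eventually constant.

We order $A^n$ lexicographically. Inserting the same letters at the same positions into two strings of equal length does not change their order.

Let $X$ be a vector space of functions from a subset of $A^n$ to $\Ft$. A string $\vb a$ is a \emph{fork} of $X$ if two members of $X$ agree at all strings smaller than $\vb a$ and differ at $\vb a$. Equivalently, $\vb a$ is the least string in the support of some member of $X$.

\begin{lem} \label{lem:fork}
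If two such spaces $X\subseteq X'$ have the same forks, then $X=X'$.
\end{lem}
\emph{Proof:}
Otherwise choose $w\in X'\setminus X$ such that the least string $\vb a$ in its support is as large as possible. Adding a member of $X$ whose support also starts at $\vb a$ contradicts this choice. \qed

\section{Admissible modules} \label{sec:adm}

For a finite set $S\subseteq\N$, let $\xi_S:=\prod_{i\in S}\xi_i$ and $\ell_S:=\sum_{i\in S}\xi_i$. Let $t_S$ and $x_S$ be the products of the $t_i$ and of the $x_i$ for $i\in S$, taken in increasing order.

\begin{lem} \label{lem:T}
\begin{enumerate}
\item $\Lambda$ is a free $\Xi$-module on the elements $t_S$, and $t_S^2=1+\ell_S$.
\item $T$ is the free group of $\DD$ on $t_1,t_2,\ldots$. The group $\Phi(T)$ has the basis consisting of all $1+\xi_B$ with $|B|\in\{1,2\}$.
\end{enumerate}
\end{lem}
\emph{Proof:}
By \eqref{eq:rel} the $t_S$ span $\Lambda$. The function
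\[ (a,b)\mapsto\prod_i(1+\xi_i)^{a_ib_i}\prod_{i>j}(1+\xi_i\xi_j)^{a_ib_j} \]
on $\bigoplus_{\N}\Ft$ is bimultiplicative, hence a cocycle. The corresponding twisted group algebra over $\Xi$ satisfies \eqref{eq:rel}, so the $t_S$ are independent. The formula for $t_S^2$ follows by induction from
\begin{equation} \label{eq:step}
 (1+\ell_S)(1+\xi_l)\prod_{j\in S}(1+\xi_j\xi_l)=1+\ell_S+\xi_l .
\end{equation}
Every element of $T$ is the product of some $t_S$ and of central involutions $1+\xi_B$. Thus $T\in\DD$. Every element of the free group of $\DD$ can be written as $x_S\prod x_i^{2b_i}\prod_{i<j}[x_i,x_j]^{c_{ij}}$ with $b_i,c_{ij}\in\{0,1\}$. If its image in $T$ is $1$, then $S=\emptyset$. The terms of degree one then give $b_i=0$, and those of degree two give $c_{ij}=0$. \qed

Let $\tau_i:=1+t_i$, so that $\tau_i^2=\xi_i$. For a tuple $a$ of $n$ nonnegative integers, put $\tau^a:=\tau_1^{a_1}\cdots\tau_n^{a_n}$. This is $0$ if some $a_i\ge4$. The remaining $\tau^a$ form an $\Ft$-basis of $\Lambda_n$.

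\begin{lem} \label{lem:mult}
The product $\tau^a\tau^b$ is the sum of $\tau^{a+b}$ and of elements $\tau^c$ with $c\ge a+b$ componentwise and $c\ne a+b$.
\end{lem}
\emph{Proof:}
We sort the factors using $\tau_j\tau_i=\tau_i\tau_j+\tau_i^2\tau_j^2(1+\tau_i)(1+\tau_j)$. Each additional product that arises is longer, and contains every $\tau_l$ at least as often as before. It also has a new central factor $\xi_i\xi_j$, so the process terminates. \qed

Let $\omega\mapsto\bar\omega$ be the homomorphism $\Z F\to\Lambda$ with $x_i\mapsto t_i$, and let $I$ be its kernel. By \eqref{eq:rel}, $*$ induces an anti-automorphism of $\Lambda$ that fixes $\Xi$. We have $t_S^*=t_S(1+\ell_S)$.

\begin{de}
Let $H\in\DD$. A right module for $H$, or for $\Phi(H)$, is \emph{admissible} if it is annihilated by $2$ and by $1+g^2+h^2+(gh)^2$ for all $g,h\in H$.
\end{de}

By Lemma~\ref{lem:T}, $\Lambda$ is an admissible $T$-module.

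\begin{lem} \label{lem:I}
Let $H\in\DD$, and fix any homomorphism $F\to H$. Then $I$ annihilates every admissible $H$-module, and $I\cap\Z\Phi(F)$ annihilates every admissible $\Phi(H)$-module. In particular, $I$ is invariant under all endomorphisms of $F$.
\end{lem}
\emph{Proof:}
Let $h_i$ be the image of $x_i$. The operators $\eta_i:=1+h_i^2$ commute and have square $0$. The commutator $[h_i,h_j]=h_i^2h_j^2(h_ih_j)^2$ acts as
\[ (1+\eta_i)(1+\eta_j)(1+\eta_i+\eta_j)=1+\eta_i\eta_j. \]
Hence the action of $\Z\Phi(F)$ factors through $\Xi$. On an $H$-module the relations \eqref{eq:rel} hold, so the action of $\Z F$ factors through $\Lambda$. \qed

\begin{de}
A triple $(G,Q,Z)$ is \emph{admissible} if $Q$ is a normal subgroup of $G$ with $G/Q\in\DD$, the subgroup $Z\le Q$ is central in $G$, and $Q/Z$ is abelian and an admissible $G/Q$-module.
\end{de}

In such a triple, commutation induces an alternating biadditive map $\langle\ ,\ \rangle$ from $Q/Z\times Q/Z$ to $Z$, and $\langle m\omega,m'\rangle=\langle m,m'\omega^*\rangle$. We write its values additively.

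In $\Gamma$ we identify $t\in T$ with $(t;0,0,0)$. We put $\rho(r):=(1;r,0,0)$, $\sigma(s):=(1;0,s,0)$, and $\chi(\gamma):=(1;0,0,\gamma)$. Let $N:=\rho(\Lambda)\sigma(\Lambda)\chi(\Lambda)$. Then $\Gamma=TN$, and $(\Gamma,N,\chi(\Lambda))$ is admissible, with
\[ (r,s)\,t=(rt,t^{-1}s),\qquad \langle(r,s),(r',s')\rangle=rs'+r's. \]
Each of $\rho(\Lambda),\sigma(\Lambda),\chi(\Lambda)$ is an admissible $T$-module.

The next lemma is a form of a standard decomposition of words (cf.\ \cite[Chapter 3]{HN}).

\begin{lem} \label{lem:dec}
Every word $w$ in $x_1,\ldots,x_n,u_1,\ldots,u_m$ is a product of words $w_E$, $E\subseteq\{1,\ldots,m\}$, each of which is a consequence of $w$. The word $w_E$ involves $u_j$ only for $j\in E$. If the $x_i$ are evaluated in $G$ and the $u_j$ in $Q$, for an admissible triple $(G,Q,Z)$, then:
\begin{enumerate}
\item $w_{\{j\}}$ is a product of conjugates of $u_j^{\pm1}$ by elements of $F_n$;
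\item $w_{\{j,l\}}=\langle u_j\omega,u_l\rangle$ for some $\omega\in\Z F_n$ that depends only on the word;
\item $w_E=1$ if $|E|\ge3$.
\end{enumerate}
\end{lem}
\emph{Proof:}
Let $d_j$ be the endomorphism that replaces $u_j$ by $1$. Start with $w$ and, for $j=1,\ldots,m$, split every factor $v$ into $d_j(v)$ and $d_j(v)^{-1}v$. Since the $d_j$ commute, we obtain consequences $w_E$ of $w$ that involve $u_j$ only for $j\in E$ and satisfy $d_j(w_E)=1$ for $j\in E$.

For $E\ne\emptyset$, the word $w_E$ lies in the normal closure $P$ of the $u_j$, which is free on the $u_j^g$ with $g\in F_n$. Modulo $[P,P,P]$, it has a unique normal form as a product of powers of these generators and of their commutators. As $d_j(w_E)=1$, every factor in this form involves every $u_j$ with $j\in E$. The claims follow because $[Q,Q,Q]=1$ and $[u_j^g,u_l^h]=\langle u_jgh^{-1},u_l\rangle$. \qed

\section{Encoding verbal subgroups} \label{sec:enc}

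Fix $r\in\N$, and let $W$ be the free right $\Lambda$-module on symbols $b_{\vb i}$ with $\vb i\in\N^r$. Every strictly increasing map $h:\N\to\N$ acts on $W$ by renaming the indices of the $b_{\vb i}$ and of the $t_j$. We call a submodule \emph{stable} if it is invariant under all these maps.

\begin{lem} \label{lem:acc}
The stable submodules of $W$ satisfy the ascending chain condition.
\end{lem}
\emph{Proof:}
Let $W_n$ be the $\Ft$-space with basis $b_{\vb i}\tau^a$, where $\vb i\in\{1,\ldots,n\}^r$ and $a\in\{0,1,2,3\}^n$. The \emph{code} of $b_{\vb i}\tau^a$ is the string of length $n$ whose $j$-th letter is
\[ (\{l: i_l=j\},\,a_j). \]
We order these finitely many letters so that a letter increases when its second entry does. We regard the elements of $W_n$ as functions on codes. For a stable submodule $X$, let $\lambda(X)$ be the set of all forks of all the spaces $X\cap W_n$.

We claim that $\lambda(X)$ is upward closed in the set of codes. Let $\vb a\in\lambda(X)$ have length $m$, and let $\vb a\lea\vb c$ for a code $\vb c$ of length $n$. Let $h:\{1,\ldots,m\}\to\{1,\ldots,n\}$ be the embedding, extended to an increasing map on $\N$. Each $l\le r$ occurs in exactly one letter of a code. Hence the inserted letters have the form $(\emptyset,c_j)$.

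Choose $w\in X\cap W_m$ whose support starts at $\vb a$, and put
\[ w':=h(w)\prod_{j\le n,\ j\notin h(\N)}\tau_j^{c_j}\ \in X\cap W_n. \]
By Lemma~\ref{lem:mult}, each code in the support of $w$ contributes to $w'$ the code obtained by inserting the letters $(\emptyset,c_j)$, together with larger codes. So the support of $w'$ starts at $\vb c$. This proves the claim.

For an ascending chain of stable submodules $X_i$, the sets $\lambda(X_i)$ are therefore eventually constant. By Lemma~\ref{lem:fork}, so are the $X_i$. \qed

For $L\in\N$, let $\SL$ be the class of groups $G$ with the following two properties, where $U:=U(G)$. The triple $(G,U,U\cap Z(G))$ is admissible, and
\begin{equation} \label{eq:L}
 [[u,x_1^2,\ldots,x_L^2],u']=1\quad\text{for all }u,u'\in U,\ x_1,\ldots,x_L\in G.
\end{equation}
The first property says that $[u,u']$, $u^2$, and $uu^{x^2}u^{y^2}u^{(xy)^2}$ are central for all $u,u'\in U$ and $x,y\in G$. It holds in $\Gamma$, because $U(\Gamma)\le N$, and hence in all of $\var\Gamma$. By additivity it suffices to require all these conditions when $u,u'$ are values of $x^4$ or $[x^2,y]$. Thus $\SL$ is a finitely based variety.

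\begin{lem} \label{lem:specht}
Every subvariety of $\SL$ is finitely based.
\end{lem}
\emph{Proof:}
Let $G$ be the free group of $\SL$ on $x_1,x_2,\ldots$. It suffices to prove the ascending chain condition for its verbal subgroups. Put $U:=U(G)$, $\Phi:=\Phi(G)$, and $Z:=U\cap Z(G)$. Then $G/U=T$, and $M:=U/Z$ is a $\Lambda$-module by Lemma~\ref{lem:I}. Define verbal subgroups by $J_0:=U$ and $J_{l+1}:=[J_l,\Phi]$, and put $J:=J_{L+1}$.

Since $[\Phi,\Phi]\le U$, the group $\Phi/J$ is nilpotent. It contains the commutator subgroup of $G/J$. By Theorem~\ref{thm:kr}, every ascending chain of verbal subgroups $V_i$ of $G$ is eventually constant modulo $J$. It remains to show that the $V_i\cap J$ are eventually constant.

Let $D$ be the ideal of $\Lambda$ generated by the $\xi_i$. Then $J_lZ/Z=MD^l$. By \eqref{eq:L}, $Y:=J_LZ$ centralizes $U$. So $Y$ is abelian and is a $\Z T$-module, and
\[ J=[Y,\Phi]=\sum_{c\in\Phi(T)}Y(c-1). \]
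For $\omega\in I$ we have $Y\omega\subseteq Z$. As $c$ is central in $T$, it follows that $Y(c-1)\omega=Y\omega(c-1)=0$. Hence $J$ is a $\Lambda$-module.

The subgroup $U$ is the normal closure of the elements $x_i^4$, $[x_i^2,x_j]$, and $[x_i,x_j,x_l]$, since the group with these relators lies in $\DD$. Therefore $J$ is generated as a module by the elements
\[ [u,x_{i_1}^2,\ldots,x_{i_L}^2,z], \]
where $u$ is one of these relators and $z$ is some $x_i^2$ or $[x_i,x_j]$. They arise from six words by substituting generators for variables. Thus, for $r=L+5$, the module $J$ is the sum of six images of $W$ under homomorphisms that commute with increasing maps. The conclusion of Lemma~\ref{lem:acc} passes to quotients and to finite sums. As each $V_i\cap J$ is a stable submodule of $J$, we are done. \qed

\begin{lem} \label{lem:ideal}
Let $\mathfrak a$ be an ideal of $\Z F$ that is invariant under all endomorphisms of $F$ and properly contains $I$. Then $(x_1^2-1)\cdots(x_L^2-1)\in\mathfrak a$ for some $L\in\N$.
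\end{lem}
\emph{Proof:}
Choose a nonzero $w\in\bar{\mathfrak a}\cap\Lambda_n$, and let $a$ be componentwise minimal such that $\tau^a$ occurs in $w$. By Lemma~\ref{lem:mult}, $\bar{\mathfrak a}$ contains
\[ w\,\tau^{(3,\ldots,3)-a}=\tau_1^3\cdots\tau_n^3=\xi_1\cdots\xi_n\,\tau_1\cdots\tau_n. \]
The substitution $t_i\mapsto t_it_{n+i}^2$ fixes $\xi_i$ and maps $\tau_i$ to $\tau_i+t_i\xi_{n+i}$. Adding the element to its image replaces the factor $\tau_i$ by $t_i\xi_{n+i}$. Doing this for $i=1,\ldots,n$ gives $\xi_1\cdots\xi_{2n}\,t_1\cdots t_n\in\bar{\mathfrak a}$. So we may take $L=2n$. \qed

\begin{lem} \label{lem:proper}
Every proper subvariety $\mathfrak U$ of $\var\Gamma$ is contained in some $\SL$.
\end{lem}
\emph{Proof:}
Let $\mathfrak a$ be the set of all $\omega\in\Z F$ such that $\langle u\omega,u'\rangle=0$ for all $G\in\mathfrak U$, all $u,u'\in U(G)$, and all homomorphisms $F\to G$. This is a two-sided ideal. It is invariant under the endomorphisms of $F$ and contains $I$. By Lemma~\ref{lem:ideal}, it is enough to find $\omega\in\mathfrak a\setminus I$.

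Let $f(x_1,\ldots,x_n)$ be a law of $\mathfrak U$ that fails in $\Gamma$. We apply Lemma~\ref{lem:dec} to
\[ w:=f(x_1u_1u_2u_3,\ \ldots,\ x_nu_{3n-2}u_{3n-1}u_{3n}). \]
Some $w_E$ takes a nontrivial value in $\Gamma$ with all $x_i\in T$ and all $u_j\in\rho(\Lambda)\cup\sigma(\Lambda)\cup\chi(\Lambda)$. This $w_E$ is a law of $\mathfrak U$, and $|E|\le2$.

If $E=\emptyset$, let $\omega:=w_E-1$. If $w_E$ is a product of conjugates $(u_j^{g})^{\pm1}$, let $\omega$ be the sum of the corresponding elements $\pm g$. If $|E|=2$, take $\omega$ from Lemma~\ref{lem:dec}\,(2). In each case $\omega\in\mathfrak a$, because $w_E$ is a law of $\mathfrak U$. In each case $\omega\in I$ would make the chosen value in $\Gamma$ trivial, by Lemma~\ref{lem:I}. So $\omega\notin I$. \qed

\section{Laws} \label{sec:laws}

Let $(a,b,c)$ run through $(1,2,3)$, $(2,3,1)$, $(3,1,2)$, and put
\begin{equation} \label{eq:law}
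 f:=\prod_{(a,b,c)}\bigl[[y,z_a,z_c,z_4]^{z_0},[y,z_b]\bigr]\,
 \bigl[[z_a,z_4,y]^{z_0},[z_b,z_c]\bigr].
\end{equation}
For $k\ge7$, let $f_k$ be obtained from $f$ by setting $z_j=x_j^2$ for $1\le j\le4$ and $z_0=x_5^2x_6^2\cdots x_k^2$.

\begin{lem} \label{lem:law}
Let $R$ be any ring, and let $H\le\GL_d(R)$ lie in $\DD$. Then $\Gamma(R,H)$ satisfies all the laws $f_k$.
\end{lem}
\emph{Proof:}
Make $R^{1\times d}\oplus R^{d\times1}$ into a right $H$-module by $(r,s)t:=(rt,t^{-1}s)$, and put $\langle(r,s),(r',s')\rangle:=rs'-r's$. For $g=(t;r,s,\gamma)$, let $\delta(g):=(r,t^{-1}s)$. If $g'$ has middle block $t'$, then $\delta(gg')=\delta(g)t'+\delta(g')$. When $t$ and $t'$ commute, this yields
\[ \delta([g,g'])=\delta(g)(t'-1)-\delta(g')(t-1). \]
If $t=t'=1$, then $[g,g']$ is the central element with corner entry $\langle\delta(g),\delta(g')\rangle$.

Let $y\in\Gamma(R,H)$, and let $z_0,\ldots,z_4$ have middle blocks in $\Phi(H)$. In $\Z H$, let $1+\mu$ and $1+\eta_j$ be the middle blocks of $y$ and $z_j$. The $\eta_j$ are central and satisfy $\eta_j^*=\eta_j$, and $\mu\mu^*=-\mu-\mu^*$. Put $(m\mid m'):=\langle m(1+\eta_0),m'\rangle$. Then $(m\omega\mid m')=(m\mid m'\omega^*)$. For $h\in\Phi(H)$ and $m=(r,s)$ we have $\langle mh,m\rangle=rhs-rh^{-1}s=0$. Hence
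\begin{equation} \label{eq:alt}
 (m\eta\mid m)=0\quad\text{for all }\eta\in\Z\Phi(H).
\end{equation}
In particular, $(\ \mid\ )$ is antisymmetric.

With $p:=\delta(y)$ and $g_j:=\delta(z_j)$, let
\[ v_j:=\delta([y,z_j])=p\eta_j-g_j\mu,\qquad q_{jl}:=\delta([z_j,z_l])=g_j\eta_l-g_l\eta_j. \]
The value of $f$ is the central element with corner entry $\Sigma_1+\Sigma_2$, where
\[ \Sigma_1:=\sum(v_a\eta_c\eta_4\mid v_b),\qquad \Sigma_2:=\sum(q_{a4}\mu\mid q_{bc}), \]
and all sums run over the three triples $(a,b,c)$. We expand $\Sigma_1$. The terms that contain $p$ twice vanish by \eqref{eq:alt}. Those that contain $p$ once add up to
\[ \sum\bigl((p\eta_b\eta_c\eta_4\mid g_a\mu)-(p\eta_a\eta_c\eta_4\mid g_b\mu)\bigr)=0. \]
Therefore
\begin{align*}
 \Sigma_1&=\sum(g_a\mu\mu^*\eta_c\eta_4\mid g_b)
 =\sum\bigl((g_b\mu\eta_c\eta_4\mid g_a)-(g_a\mu\eta_c\eta_4\mid g_b)\bigr)\\
 &=-\sum(g_a\eta_4\mu\mid q_{bc})
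 =-\Sigma_2-\Bigl(g_4\mu\Bigm|\sum q_{bc}\eta_a\Bigr).
\end{align*}
Since $\sum q_{bc}\eta_a=0$, we obtain $\Sigma_1+\Sigma_2=0$. \qed

\begin{lem} \label{lem:K}
For every $k\ge7$ there is a finite group $K$ that does not satisfy $f_k$, but satisfies every law of $\Gamma$ in fewer than $k$ variables.
\end{lem}
\emph{Proof:}
We first construct $K$. Let $Q_0$ be generated by a central involution $\zeta$ and by involutions $e_S$ for $S\subseteq\{1,\ldots,k\}$. Here $[e_S,e_{S'}]=\zeta$ if $S'$ is the complement of $S$, and $[e_S,e_{S'}]=1$ otherwise. So $Q_0$ is a central product of dihedral groups of order $8$. We identify $Q_0/\langle\zeta\rangle$ with $\Xi_k$ via $e_S\mapsto\xi_S$. The commutator of elements with images $m,m'$ is then $\zeta^{\theta(mm')}$, where $\theta$ is the coefficient of $\xi_1\cdots\xi_k$.

For $B\subseteq\{1,\ldots,k\}$ with $|B|\in\{1,2\}$, let $\alpha_B$ fix $\zeta$, and let
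\[ \alpha_B(e_S):=\begin{cases}e_Se_{S\cup B}&\text{if }S\cap B=\emptyset,\\ e_S&\text{otherwise.}\end{cases} \]
On $\Xi_k$ this is multiplication by $1+\xi_B$, which preserves $\theta(mm')$. Since $k>4$, no two of the sets $S$, $S\cup B$, $S\cup B'$, $S\cup B\cup B'$ are complementary. It follows that the $\alpha_B$ respect the defining relations, have order $2$, and commute. By Lemma~\ref{lem:T}, they define an action of $C:=\Phi(T_k)$ on $Q_0$ that induces multiplication on $\Xi_k$.

Consider the group of all functions $\psi:T_k\to Q_0$ with $\psi(tc)=\psi(t)^c$ for $c\in C$. The group $T_k$ acts on it by $\psi^{t'}(t):=\psi(t't)$. Let $Q$ be its quotient by the subgroup of those functions into $\langle\zeta\rangle$ that take the value $\zeta$ on an even number of cosets of $C$. We identify $Q_0$, with its $C$-action, with the image of the functions supported on $C$. Put $K:=Q\rtimes T_k$ and $e:=e_\emptyset$.

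The element $\zeta$ is central in $K$. As a $C$-module, $Q/\langle\zeta\rangle$ is a direct sum of copies of $\Xi_k$. So $(K,Q,\langle\zeta\rangle)$ is admissible. The $T_k$-conjugates of $e$ generate $Q$ modulo $\langle\zeta\rangle=[Q,Q]$, and hence they generate $Q$.

Next we evaluate $f_k$ at $y=e$ and $x_j=t_j$. The $z_j$ commute with each other, and each of the three remaining factors of \eqref{eq:law} is $\zeta$ raised to
\[ \theta\bigl(\xi_1\xi_2\xi_3\xi_4(1+\xi_5)\cdots(1+\xi_k)\bigr)=1. \]
Hence $f_k$ takes the value $\zeta\ne1$.

Now let $n<k$, let $h_1,\ldots,h_n\in T_k$, and let $H:=\langle h_1,\ldots,h_n\rangle$. We claim the following.
\begin{itemize}
\item[$(*)$] For each $T_k$-conjugate $u$ of $e$, the $\Phi(H)$-conjugates of $u$ generate an abelian group, which is an admissible $\Phi(H)$-module.
\end{itemize}
As $C$ is central in $T_k$, we may assume that $u=e$. By Lemma~\ref{lem:T}, $\Phi(H)$ lies in the subalgebra of $\Xi_k$ generated by the $n$ linear forms $1+h_i^2$. The map $\theta$ vanishes on this subalgebra. So the conjugates in question are commuting involutions.

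For $j\le3$, let $P_j$ be generated by the $e_S$ with $|S|\le j$. Since $k\ge7$, it is abelian and maps injectively into $\Xi_k$. We show by induction on $|S|$ that $e^{1+\ell_S}\in P_1$, where $1+\ell_S$ is read as an element of $C$. Let $l\notin S$. By \eqref{eq:step}, the conjugate of $e$ by $1+\ell_S+\xi_l$ arises from $e^{1+\ell_S}$ by applying automorphisms $\alpha_B$ with $l\in B$. These leave invariant the subgroup generated by $P_1$ and by the $e_{S'}$ with $l\in S'$ and $|S'|\le3$. So the result lies in $P_3$. Its image in $\Xi_k$ has degree at most one, and hence it lies in $P_1$.

Consequently, for $g,h\in H$, the product $ee^{g^2}e^{h^2}e^{(gh)^2}$ lies in $P_1$ and has image $0$ in $\Xi_k$. It is therefore trivial, which proves $(*)$.

Finally, let $v(x_1,\ldots,x_n)$ be a law of $\Gamma$ with $n<k$. Every element of $K$ is the product of an element of $T_k$ and of conjugates of $e$. So we replace each $x_i$ in $v$ by $x_i$ times a product of new variables $u_j$, and apply Lemma~\ref{lem:dec} to the resulting word $w$. Each $w_E$ is a law of $\Gamma$. We must show that it is trivial in $K$ when $x_i=h_i\in T_k$ and the $u_j$ are $T_k$-conjugates of $e$.

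This is clear for $E=\emptyset$ and for $|E|\ge3$. If $w_E=\langle u_j\omega,u_l\rangle$, we evaluate in $\Gamma$ at $x_i=t_i$, $u_j=\rho(1)$, $u_l=\sigma(1)$ and get $\bar\omega=0$. Then $w_E$ is trivial in $K$ by Lemma~\ref{lem:I}.

It remains to treat a product $w_E$ of conjugates of $u^{\pm1}$ for a single variable $u$. We collect these conjugates according to the cosets of $\Phi(F_n)$. In every admissible triple this gives
\begin{equation} \label{eq:collect}
 w_E=\prod_{S\subseteq\{1,\ldots,n\}}g_S^{\,x_S}\cdot\langle u\omega,u\rangle .
\end{equation}
Here $g_S$ is a word in the $u^\varphi$ with $\varphi\in\Phi(F_n)$, and $\omega\in\Z F_n$ involves no element of $\Phi(F_n)$. Both depend only on the word $w_E$. Let $\omega_S\in\Z\Phi(F_n)$ record the exponent sums in $g_S$.

Evaluating in $\Gamma$ at $x_i=t_i$ and $u=\rho(1)$ yields $\sum_S\bar\omega_St_S=0$. So all $\bar\omega_S$ are $0$. By $(*)$ and Lemma~\ref{lem:I}, every $g_S$ is trivial in $K$.

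Now evaluate in $\Gamma$ at $x_i=t_i$ and $u=\rho(1)\sigma(1)$. Each $g_S$ has its entries in $\Xi$, and $\bar\omega_S=0$, so $g_S\in\chi(\Xi)$. The last factor of \eqref{eq:collect} is $\chi(\bar\omega+\bar\omega^*)$. Write $\bar\omega=\sum_{S\ne\emptyset}c_St_S$ with $c_S\in\Xi_n$. Then
\[ \bar\omega+\bar\omega^*=\sum_{S\neq\emptyset}c_S\ell_St_S \]
lies in $\Xi$, which forces $c_S\ell_S=0$ for all $S\neq\emptyset$. A linear change of variables shows that the annihilator of $\ell_S$ in $\Xi_n$ is $\ell_S\Xi_n$. So $c_S=c_S'\ell_S$ for some $c_S'\in\Xi_n$. Choose $\nu\in\Z F_n$ with $\bar\nu=\sum c_S't_S$. Then $\bar\omega=\bar\nu+\bar\nu^*$, and in $K$ we get
\[ \langle u\omega,u\rangle=\langle u\nu,u\rangle+\langle u,u\nu\rangle=0. \]
Thus $w_E$ is trivial in $K$. \qed

\begin{thm} \label{thm:interval}
A variety of groups that contains $\Gamma$ and satisfies $f_k$ for all $k\ge7$ is not finitely based.
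\end{thm}
\emph{Proof:}
A finite basis would consist of laws of $\Gamma$ in fewer than $k$ variables, for some $k\ge7$. The group $K$ of Lemma~\ref{lem:K} would then belong to the variety, although it does not satisfy $f_k$. \qed

\begin{thm} \label{thm:limit}
The group $\Gamma$ generates a limit variety.
\end{thm}
\emph{Proof:}
By Lemma~\ref{lem:law} and Theorem~\ref{thm:interval}, $\var\Gamma$ is not finitely based. Its proper subvarieties are finitely based by Lemmas~\ref{lem:proper} and~\ref{lem:specht}. \qed

We now pass to characteristic zero. Let $\Pi$ be the subgroup of order $16$ of $\GL_2(\Z[i])$ generated by the scalar $i$ and by
\[ \pi_1:=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad \pi_2:=\begin{pmatrix}1&0\\0&-1\end{pmatrix}. \]
All its squares are $\pm1$, so $\Pi\in\DD$. The subgroup $G_0:=\Gamma(\Z[i],\Pi)$ of $\GL_4(\Z[i])$ is an extension of a finitely generated nilpotent group of class $2$ by $\Pi$. In particular it is polycyclic.

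\begin{cor} \label{cor:poly}
The polycyclic linear group $G_0$ is not finitely based.
\end{cor}
\emph{Proof:}
By Lemma~\ref{lem:law} and Theorem~\ref{thm:interval}, it suffices to show that every law $v(x_1,\ldots,x_n)$ of $G_0$ holds in $\Gamma$. By induction on the length of $v$, there are $\alpha_j,\beta_j,\omega_{jl}\in\Z F_n$ and $\varepsilon_j\in\Z$ such that the value of $v$ at the matrices $(h_j;r_j,s_j,\gamma_j)$, over any ring, is
\[ \Bigl(v(h);\ \sum r_j\alpha_j(h),\ \sum\beta_j(h)s_j,\
 \sum\varepsilon_j\gamma_j+\sum r_j\omega_{jl}(h)s_l\Bigr). \]
Since $v$ is a law of $G_0$, the elements $v-1,\alpha_j,\beta_j,\omega_{jl},\varepsilon_j$ vanish at all $h\in\Pi^n$. By Lemma~\ref{lem:I}, we are done if every $\omega\in\Z F_n$ with this property lies in $I$.

As $\Pi\in\DD$, we may regard $\omega$ as an element of the group ring $\Z T_n$. Write
\[ \omega=\sum_{a\in\{0,1,2,3\}^n}t_1^{a_1}\cdots t_n^{a_n}\,\omega_a\qquad\text{with }\omega_a\in\Z[T_n,T_n]. \]
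Replacing each $h_j$ by $i^{b_j}h_j$ multiplies the summand for $a$ by $i^{a\cdot b}$. Hence every $\omega_a$ vanishes on $\Pi^n$.

We identify $z=\prod_{j<l}[t_j,t_l]^{z_{jl}}$ with the alternating matrix $(z_{jl})$ over $\Ft$, and write $\omega_a=\sum_zn_zz$. For $p,q\in\Ft^n$, the value of $z$ at $h_j=\pi_1^{p_j}\pi_2^{q_j}$ is $(-1)^{p^{\mathsf T}zq}$. Fix $S\subseteq\{1,\ldots,n\}$, and let $z_S$ be the corresponding principal submatrix. Summing over all $p,q$ supported on $S$ and dividing by $2^{|S|}$, we obtain
\[ \sum_zn_z\,|\ker z_S|=0. \]
Modulo $2$, the number $|\ker z_S|$ equals $\det z_S$. This equals the Pfaffian of $z_S$ (taken as $0$ for odd $|S|$), which is the coefficient of $\xi_S$ in $\bar z=\prod_{j<l}(1+\xi_j\xi_l)^{z_{jl}}$. So every coefficient of $\bar\omega_a$ is $0$, and $\omega\in I$. \qed

\section{Concluding remarks}

The group $\Gamma$ is soluble, and it has exponent $8$: the fourth power of $(t;r,s,\gamma)$ lies in $N$, and its square is $\chi(r(1+t)^6s)=1$. By Theorem~\ref{thm:limit}, $\var\Gamma$ has only countably many subvarieties, and they satisfy the descending chain condition.

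We have specified the limit variety by a generating group, and we do not know a convenient infinite basis of its laws. The construction depends on the prime $2$, and it gives no limit variety of odd exponent.

The nilpotent subgroup of finite index in $G_0$ has class $2$, and both Lemma~\ref{lem:law} and Lemma~\ref{lem:K} rest on its commutator map. Our arguments do not decide whether every finite extension of an abelian group is finitely based.

\end{document}
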